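\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\erf}{erf}

\begin{document}
\title{Order-one instability of every shear boundary layer\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
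We prove that every shear boundary layer under a nonzero outer flow is unstable at
order one in the inviscid limit of the three-dimensional Navier--Stokes equations.
A force smaller than every power of the viscosity $\nu$, in every Sobolev norm,
changes the velocity by a fixed amount in a fixed fraction of the layer, within a time
that does not depend on $\nu$. The profile may be concave, and hence stable for the Euler
equations. For such profiles the known nonlinear instabilities stop short of the amplitude
$\nu^{1/4}$. For an impulsively started plate, Prandtl's approximation is destroyed in a
time that tends to zero with $\nu$. The proof follows an oblique Tollmien--Schlichting wave
across the upper branch of the neutral curve. The wave grows and dies, but its critical layer
leaves behind a weak cross-flow. This cross-flow has an inviscid instability, whose rolls
overturn the boundary layer.
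\end{abstract}

\tableofcontents

\section{Introduction}

Prandtl's theory describes a slightly viscous flow as an Euler flow plus a layer of
thickness $\sqrt\nu$, up to an error that tends to zero uniformly. Heisenberg, Tollmien,
Schlichting and Lin predicted that such layers carry slowly growing waves (see
\cite{Lin,DR}), and Grenier, Guo and Nguyen \cite{GGN} constructed these waves rigorously.
The question behind this theory is whether the waves actually destroy the layer. We show
that in three dimensions they do, whatever the profile.

We consider
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \nabla\cdot u=0,\qquad u|_{z=0}=0,
\end{equation}
for $(x,y,z)\in(\RR/2\pi\ZZ)^2\times\RR_+$. A \emph{profile} is a measurable function $U_0$ with
\[
|U_0(z)-U_+|\le Ce^{-\eta_0z}
\]
for some $\eta_0>0$ and $U_+\ne0$. After a reflection we may take $U_+>0$. Let $U(t,z)$
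solve $\partial_tU=\partial_z^2U$ with $U(t,0)=0$ and $U(0,\cdot)=U_0$. Then
\[
u_s^\nu=\big(U(t,z/\sqrt\nu),0,0\big)
\]
solves \eqref{NS} with $f=0$. It is exactly the sum of a constant Euler flow and its
Prandtl layer. Such expansions are stable for a short time under analytic perturbations
\cite{SC}, and for concave profiles in the plane under Gevrey perturbations \cite{GMM}.
For perturbations of size $\nu^N$ in Sobolev norms, the known results fall into two groups.

\bigskip
{\bf Profiles with an inviscid instability.} If the Rayleigh equation has a growing mode,
perturbations grow at the rate $\nu^{-1/2}$. Grenier \cite{Gr} followed them up to the amplitude
$\nu^{1/4}$. Grenier and Nguyen \cite{GN1} reached order one for analytic profiles, allowing
a force of size $\nu^N$; see also \cite{BG}. Such profiles must have an inflection point.

\bigskip
{\bf Profiles with no inviscid instability.} This is the case of concave profiles,
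among them $\erf z$, $\tanh z$ and $1-e^{-z}$. The growing modes are now the
Tollmien--Schlichting waves of \cite{GGN}, whose rate is only $\nu^{-1/4}$. Grenier and Nguyen
\cite{GN2} and Bian and Grenier \cite{BG} followed them up to the amplitude $\nu^{1/4+\theta}$,
for any $\theta>0$, again with a force of size $\nu^N$. At the amplitude $\nu^{1/4}$ the nonlinear
terms balance the linear growth, and numerical evidence discussed in \cite{BG}
suggests that the wave saturates there. An error of this size is compatible with
Prandtl's approximation. Whether these layers are unstable at order one was left open.

\bigskip
Let $\lambda(t)=\partial_zU(t,0)$ be the wall shear. We call $t_0>0$ \emph{admissible} if
\begin{equation}\label{H}
U(t_0,z)>0\ \text{ for }z>0,\qquad\text{and}\qquad
\lambda>0,\quad\dot\lambda<0,\quad 2\lambda\ddot\lambda<15\dot\lambda^2\quad\text{at }t_0 .
\end{equation}

\begin{theorem}\label{main}
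For every profile, all sufficiently large times are admissible. Let $t_0$ be admissible and
let $T>t_0$. Then there is $\sigma>0$ with the following property. For all small $\nu$ there are
a smooth force $f^\nu$, a global solution $u^\nu$ of \eqref{NS} that is smooth for $t>0$,
and a time $T_\nu\le T$, such that $u^\nu=u^\nu_s$ for $t\le t_0/2$,
\begin{equation}\label{smallf}
\sup_{t\ge0}\|f^\nu(t)\|_{H^s}\le C_{N,s}\,\nu^N\qquad\text{for all $N$ and $s$},
\end{equation}
and
\begin{equation}\label{dev}
\|u^\nu(T_\nu)-u_s^\nu(T_\nu)\|_{L^p}\ge\sigma\,\nu^{1/(2p)}\qquad\text{for all }1\le p\le\infty .
\end{equation}
In particular $\|u^\nu(T_\nu)-u^\nu_s(T_\nu)\|_{L^\infty}\ge\sigma$.
\end{theorem}

In each $L^p$, the lower bound \eqref{dev} has the size of Prandtl's corrector itself.
For $U_0=\erf z$ and $U_0=\tanh z$ all small times are admissible, so $T>0$ is arbitrary.
The classical problem of a plate set into motion at $t=0$ has a stronger conclusion.

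\begin{theorem}\label{plate}
Let $U_0\equiv1$, so that $u^\nu_s=(\erf(z/2\sqrt{\nu t}),0,0)$. There is an absolute constant
$\sigma>0$ with the following property. For every $\theta\in(0,1)$ and all small $\nu$, there
are a smooth force satisfying \eqref{smallf} and a global solution of \eqref{NS} with datum
$(1,0,0)$, smooth for $t>0$, such that $\|u^\nu(T_\nu)-u^\nu_s(T_\nu)\|_{L^\infty}\ge\sigma$
for some $T_\nu\le\nu^\theta$.
\end{theorem}

These statements have three limits. The third dimension is essential in our proof, and we
obtain nothing for planar perturbations. As in \cite{GN1,GN2,BG}, we use a small force.
Finally, for a general profile the time $T$ is independent of $\nu$, but we do not show that it can
be taken small.

We never follow a Tollmien--Schlichting wave into its strongly nonlinear regime. As the layer
thickens, the upper branch of the neutral curve moves. Under \eqref{H} it sweeps a wave
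from the unstable side to the stable side. We let this wave reach a very small amplitude and
then die. If it is oblique, it leaves behind a spanwise mean flow of size
$\nu^{1/2-1/160}$, which diffuses through the whole layer. The Reynolds number of this cross-flow
tends to infinity, and its profile is that of an unstable wall jet. Its instability is independent
of $x$, so the streamwise velocity is carried as a passive scalar. Rolls of tiny speed then displace
this scalar by a fixed fraction of the thickness of the layer.

Several of these effects are classical in the physical literature: mean flows driven by
three-dimensional waves \cite{BL,HS}, cross-flow instability \cite{GSW}, the long-wave instability of
jets \cite{DH}, and the lift-up of streamwise velocity \cite{EP}. Liu, Ma, Wu and Zhang
\cite{LMWZ} proved spectral instability for a class of layers in which a cross-flow is given in advance.
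Chen, Wu and Zhang \cite{CWZ} constructed modes on both sides of the upper branch when
$\partial_z^2U(0)<0$. Here the heat equation forces $\partial^2_zU(t,0)=0$, and we also need
resolvent bounds, so we give a separate analysis. It uses the classical Reynolds stress identity
\cite{Lin} in place of the Rayleigh--Airy iteration of \cite{GGN}. In the last step we borrow from
\cite{GN1} the idea of summing the amplitude expansion in analytic norms, and from
\cite{Mae,NN} the vorticity boundary condition and the $L^1$ analytic norms. The main new point
is that the layer can be made to generate the unstable cross-flow by itself.

\bigskip\noindent
{\bf Notation.} Primes denote $\partial_z$, dots denote time derivatives, and $\|\cdot\|$ is the norm of
$L^2(\RR_+)$. We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$ with $C$ independent of the
Reynolds number $R$, and $X\approx Y$ if both $X\lesssim Y$ and $Y\lesssim X$.
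\emph{The symbol $o(Y)$ always means $O(R^{-a}Y)$ for some $a>0$.}

\section{Strategy of proof}

\subsection{The two steps}

After a change of scale (Section \ref{sec-end}) we have $U_+=1$ and $\eta_0=4$, and \eqref{NS} becomes
\begin{equation}\label{NSR}
\partial_tu+\sqrt2R\,(u\cdot\nabla u+\nabla p)=\Delta u+f,\qquad\nabla\cdot u=0,\qquad u|_{z=0}=0 .
\end{equation}
The period in $x$ and $y$ is $2\pi\Pi$, where $\Pi\ge R^{1/2}$. Put
\[
V_t(z)=\frac{z\,e^{-z^2/4t}}{2\sqrt\pi\,t^{3/2}} .
\]

\begin{proposition}[Generation of a cross-flow]\label{P1}
Let $t_0$ be admissible and let $N\ge1$. For large $R$ there is a solution of \eqref{NSR} whose
force is smooth, is supported in a time interval $|t-t_0|\le o(1)$, and satisfies
\[
\sup_{t,x,y}\|\partial^j_{x,y,z}f\|\le R^{-N}\qquad(|j|\le N).
\]
Before this interval the solution is $(U,0,0)$. After it, the solution is a parallel flow
$(\bar U,MV,0)(t,z)$, where $M$ is a constant and
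\[
RM\approx R^{1/80},\qquad \|\bar U-U\|_{C^1}=o(1),\qquad
\sup_{|\im z|\le1}e^{|\re z|}\,|V(t,z)-V_{t-t_0}(z)|=o(1),
\]
uniformly for $t-t_0$ in compact subsets of $(0,\infty)$.
\end{proposition}

The second step concerns flows that do not depend on $x$:
\begin{equation}\label{25D}
\partial_\tau u+(u_2\partial_y+u_3\partial_z)u+\nabla p=\kappa\Delta u+f,\qquad
\partial_yu_2+\partial_zu_3=0,\qquad u|_{z=0}=0 .
\end{equation}
Here $(u_2,u_3)$ solves the planar Navier--Stokes equations and $u_1$ is a passive scalar, so
smooth solutions are global. In this step $\kappa^{-1}$ plays the role of $R$.

\begin{proposition}[Instability of the cross-flow]\label{P2}
Let $V_*=V_t$ for some $t>0$, and let $U_*$ be bounded, real analytic and not constant.
There are $k,\sigma_0,Z_0>0$ with the following property. Fix $N$ and $a>0$, and let $\kappa$ be small.
Let $(\bar U,V,0)$ be a parallel solution of \eqref{25D} with $f=0$ such that, for
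$-|\log\kappa|^2\le\tau\le0$,
\[
\|\bar U-U_*\|_{C^1}+\sup_{|\im z|\le1/2}e^{|\re z|/2}|V-V_*|\le\kappa^a .
\]
Then there is a smooth force, $2\pi/k$-periodic in $y$, supported in $-|\log\kappa|^2<\tau<0$, and of
size $O(\kappa^N)$ in every Sobolev norm, such that the solution issued from $(\bar U,V,0)$ satisfies
\[
\int_0^{2\pi/k}\!\!\int_0^{Z_0}|u_1-\bar U|\,dz\,dy\ge\sigma_0\qquad\text{for some }\tau\in[-1,0].
\]
\end{proposition}

Sections \ref{sec-airy}--\ref{sec-cross} prove Proposition \ref{P1}, and Sections
\ref{sec-ray}--\ref{sec-nl} prove Proposition \ref{P2}.

\subsection{Scales and operators}

Define $R_0>0$ by requiring that the function
\begin{equation}\label{gamma}
\gamma(t)=\lambda^{3/2}\Big((2R_0)^{-1/2}+\pi\dot\lambda\lambda^{-15/2}\Big)
\end{equation}
vanish at $t_0$. By \eqref{H} this is possible, and
$\dot\gamma(t_0)=\frac\pi2\lambda^{-7}(2\lambda\ddot\lambda-15\dot\lambda^2)<0$.
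Our wave number $h$ is the point of $\sqrt2\,\Pi^{-1}\ZZ$ closest to $(R_0/R)^{1/8}$. Thus
\[
h^8R=R_0+o(1),\qquad\text{and we put}\qquad\delta=h^{7/3}.
\]
The wave will have a critical layer of width $\delta$ at a height of order $h$, and a wall
layer of width $h^3$. Its growth rate will be close to $R_0h^{-4}\gamma(t)$, so it lives for a time of
order $h^2$.

Let $\zeta=\min(z,1)$. Fix a small compact interval $I$ around $t_0$. For $t\in I$ we have
$U\approx\zeta$ and $\lambda\approx1$, and all derivatives of $U-1$ are $O(e^{-4z})$. The heat equation gives
$U''=\dot\lambda z+O(z^2)$. For a fixed integer $n\ge1$, on which constants may depend, let
\[
\alpha=nh,\qquad\eps=\frac1{i\alpha R},\qquad\text{so that }|\eps|\approx\delta^3=h^7 .
\]
The phase speed $c$ lies in the rectangle
\[
\cQ=\Big\{c:\ \tfrac12\le\lambda(t_0)\,h^{-1}\re c\le\tfrac32,\quad|\im c|\le C_0h^3\Big\},
\]
where $C_0$ is large and fixed. The critical point $z_c\approx h$ is defined by $U(z_c)=\re c$.

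The Dirichlet inverse of $\partial_z^2-\alpha^2$ is
\[
G\omega(z)=-\int_0^\infty g_z(z')\omega(z')\,dz',\qquad
g_z(z')=\frac12\int_{|z-z'|}^{z+z'}e^{-\alpha r}\,dr .
\]
The kernel is symmetric and $1$-Lipschitz, and $0\le\min(z,z')-g_z(z')\le\alpha zz'$.
We define the Airy and Orr--Sommerfeld operators by
\[
\cA=U-c-\eps\partial_z^2,\qquad Orr_n\,\omega=\cA\omega-U''G\omega .
\]
The operator $Orr_n$ is always understood with the no-slip constraint
\begin{equation}\label{noslip}
(G\omega)'(0)=-\int_0^\infty e^{-\alpha z}\omega\,dz=0 .
\end{equation}
The harmless viscous term $\eps\alpha^2\omega$ will be treated as a source.

\subsection{Function spaces}

We use the weights
\[
d=|U-\re c|+\delta\approx\min(|z-z_c|,1)+\delta,\qquad \ell=\Big(\frac{\delta^3}d\Big)^{1/2},\qquad
W=e^z\Big(\frac{z+h^3}{z+h}\Big)^{3/4}.
\]
Direct computation gives $\zeta e^z\lesssim W\le e^z$, $\ \zeta/(d\ell)\lesssim h^{-11/3}$, and
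\begin{equation}\label{weights}
\Big\|\frac{1+z}W\Big\|\lesssim1,\quad
\Big\|\frac{1+z}{Wd^{1/2}}\Big\|\lesssim h^{-1/2},\quad
\Big\|\frac z{Wd}\Big\|\lesssim h^{-1/6},\quad
\Big\|\frac{z\zeta}{Wd^2}\Big\|\lesssim h^{-3/2}.
\end{equation}
Vorticities and sources are measured by
\[
\|\omega\|_W=\|W\omega\|,\qquad
\|f\|_Y=\inf\big\{\|f_0\|_W+h^{-4/3}\|f_1\|_W:\ f=f_0+(\zeta f_1)'\big\}.
\]
By \eqref{weights},
\begin{equation}\label{ell}
|G\omega|\lesssim\zeta\|\omega\|_W,\qquad|(G\omega)'|\lesssim\|\omega\|_W .
\end{equation}
Fluxes are measured in $\cF=e^{-z}(L^1+L^2)$. Since $\zeta e^z\lesssim W$, we have
$\|\omega_2\,G\omega_1\|_\cF\lesssim\|\omega_1\|_W\|\omega_2\|_W$.
We denote by $\cZ$ the space of continuous functions with finite norm $\sup|\phi|/(1+z)$.

For a function of time with values in one of these spaces, we write
\[
X=\cO(h^p)\quad\text{if}\quad\sup_t\|(\delta\partial_t)^jX\|\le C_jh^p\ \text{ for every }j\ge0 .
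\]

\section{Airy equations}\label{sec-airy}

\subsection{Weighted estimates}

\begin{lemma}\label{L-airy}
With the Dirichlet condition at $z=0$, the operator $\cA$ has an inverse $S$, which is symmetric for
the pairing $\int fg$. If $\rho$ is a fixed product of real powers of $e^z$, $d$, $z+h$ and $z+h^3$, then
$\eta=S(f_0+f_1')$ satisfies
\[
\|\rho\eta\|+\|\rho\ell\eta'\|\lesssim\|\rho f_0/d\|+\|\rho f_1/(d\ell)\| .
\]
\end{lemma}

\begin{proof}
Give $H^1_0$ the norm $\|\eta\|_H^2=\|d^{1/2}\eta\|^2+\delta^3\|\eta'\|^2$, and let
$\chi=(U-\re c)/d$. Since $|\chi'|\lesssim1/\delta$, multiplication by $\chi$ is bounded on $H$.
As $\eps=-i|\eps|$,
\begin{align*}
-\im\langle\cA\eta,\eta\rangle&=|\eps|\|\eta'\|^2+\im c\,\|\eta\|^2,\\
\re\langle\cA\eta,\chi\eta\rangle&=\int\frac{(U-\re c)^2}d|\eta|^2+O\big(\delta^{3/2}\|\eta'\|\|\eta\|_H\big).
\end{align*}
The last integral controls $\int d|\eta|^2$ outside $|z-z_c|\le\delta$. By Poincar\'e's inequality, together with
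$\delta^3\|\eta'\|^2$ it controls the remaining part as well. Since $|\im c|\ll\delta$, we get
$\|\eta\|_H\lesssim\|\cA\eta\|_{H^*}$. The adjoint is the complex conjugate of $\cA$, so $\cA$ is
invertible. This proves the case $\rho=d^{1/2}$.

Conjugation by a weight $w$ with $|w'|\le\theta w/\ell$ changes $\cA:H\to H^*$ by $O(\theta)$, so the
estimate holds for $\rho=wd^{1/2}$ when $\theta$ is small. Every weight in the statement is comparable to one of
this form. To see this, replace $d$ by $d+C\delta$ and $z+h^3$ by $z+Ch^3$ with $C$ large, and use that $\ell\le\delta$
everywhere and $\ell\approx h^3$ for $z\le z_c/2$.
\end{proof}

\subsection{An approximate inverse}

The function $\mathsf H(Z)=i\int_0^\infty e^{-irZ-r^3/3}dr$ solves $Z\mathsf H+i\mathsf H''=1$.
For $|\im Z|\le1$ and large $Z$, integration by parts gives $\mathsf H=Z^{-1}+O(Z^{-4})$, and this
expansion may be differentiated. Fourier inversion gives $\int_\RR\im\mathsf H=\pi$. Define
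\[
E=\delta_1^{-1}\,\mathsf H\big((U-c)/\delta_1\big),\qquad\delta_1^3=|\eps|\,U'(z_c)^2 .
\]
Since $U'^2-U'(z_c)^2=O(d)$, we have
\begin{equation}\label{E}
|E|\lesssim d^{-1},\quad|E'|\lesssim d^{-2},\quad|(U-c)E-1|\lesssim\delta^3d^{-3},\quad
|\cA E-1|\lesssim\delta^3d^{-2}.
\end{equation}
Write $\im E=E_1+(\im c)E_2$, where $E_1$ is the value of $\im E$ at $\im c=0$. Then
\begin{equation}\label{E12}
|E_1|\lesssim\delta^3d^{-4},\qquad\int_{|z-z_c|\le h^2}E_1=\frac\pi\lambda+o(1),\qquad|E_2|\lesssim d^{-2}.
\end{equation}
For $z\ge h^{1/2}$, both $UE$ and $U^2E_2$ equal $1+O(h^{1/2})$. Splitting at $z=h^{1/2}$ gives
\begin{equation}\label{Elim}
\int(1+z)^3|U''|\,|E-1/U|\,dz=o(1).
\end{equation}

\begin{lemma}\label{L-app}
Let $g$ be Lipschitz with $g(0)=0$, and let $\mathsf e=Sg-gE$.
\begin{itemize}
\item[(a)] If $|g'|\lesssim1$, then $\|\mathsf e/W\|\lesssim h^{2/3}$, $\ \|Sg/W\|\lesssim h^{-1/6}$ and
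$\|\zeta(Sg)'/W\|\lesssim h^{-3/2}$.
\item[(b)] If $|g|+|g'|\lesssim e^{-3z}$, then $\int e^z|\mathsf e|=o(1)$ and $\int ze^z|\mathsf e|=o(h^3)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\mathsf e(0)=0$ and $\cA\mathsf e=g(1-\cA E)+\eps g'E'+(\eps g'E)'$. Lemma \ref{L-airy} with the
weight $\rho d$, and \eqref{E}, give
\[
\|\rho d\,\mathsf e\|+\|\rho d\ell\,\mathsf e'\|\lesssim\delta^{3/2}\big\|\rho d^{-1/2}(|g|+|g'|)\big\| .
\]
For (a) take $\rho=1/W$. The right side is $O(h^3)$, so $\|\mathsf e/W\|\lesssim h^{2/3}$ and
$\|\zeta\mathsf e'/W\|\lesssim h^{-2/3}$. The term $gE$ is estimated by \eqref{weights} and \eqref{E}.
For (b) take $\rho=e^{2z}$. The right side is $O(h^{7/2}|\log h|^{1/2})$. Conclude by the
Cauchy--Schwarz inequality, using $\|e^{-z}/d\|\lesssim h^{-7/6}$ and $\|ze^{-z}/d\|\lesssim h^{-1/6}$.
\end{proof}

\subsection{The wall layer}

Let $\mu=(-i\alpha Rc)^{1/2}$, with $\re\mu\approx|\mu|\approx h^{-3}$. Since $\cA e^{-\mu z}=Ue^{-\mu z}$,
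the function $\mu e^{-\mu z}-S(U\mu e^{-\mu z})$ lies in the kernel of $\cA$. By Lemma \ref{L-airy} with
$\rho=e^z(1+z/h^3)^3$, its second term has weighted norm $O(h^{1/2})$. This is smaller by a factor $h^2$ than
the norm of the first term. Let $b$ be the multiple of this function with $\int e^{-\alpha z}b=1$. Then
\begin{equation}\label{b}
\|b\|_W\lesssim1,\quad\|b/d\|_W\lesssim h^{-1},\quad\int z^je^z|b|\lesssim h^{3j}\ \ (0\le j\le2),\quad
\int zb=\frac1\mu+O(h^5).
\end{equation}
The solution of $\cA\omega=f$ under the constraint \eqref{noslip} is
\[
Pf=Sf-\Big(\int e^{-\alpha z}Sf\Big)\,b .
\]

\begin{lemma}\label{L-P}
We have
\[
\|Sf\|_W+\|Pf\|_W\lesssim\min\big(\|f/d\|_W,\ \delta^{-1}\|f\|_Y\big),\qquad
\|GPf\|_{L^\infty}\lesssim h^{-1/6}\|f\|_Y .
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{L-airy}, from $\zeta/(d\ell)\lesssim\delta^{-1}h^{-4/3}$, and from
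\eqref{b}. For the second, write $f=f_0+(\zeta f_1)'$. By symmetry,
$GSf(z)=-\int f_0\,Sg_z+\int\zeta f_1(Sg_z)'$, and Lemma \ref{L-app}(a) applies. The term containing $b$ is
$O(h^3\delta^{-1}\|f\|_Y)$.
\end{proof}

\section{Study of the dispersion relation}

This section proves the following two propositions. The linear form $m$ is
\[
m(\phi)=-\|U'\|^{-2}\int U''\phi,\qquad\text{so that }m(U)=1 .
\]

\begin{proposition}[The Tollmien--Schlichting mode]\label{P-mode}
Let $n=1$. There are $c(t)\in\cQ$ and $\omega_*(t)$, smooth in $t\in I$, with $Orr_1\omega_*=0$.
Put $\phi_*=G\omega_*$ and $\vartheta_*=S(U'\phi_*)$. Then $c=h/\lambda+o(h)$ and, for every $j\ge0$,
\begin{gather}
\partial_t^jc=O(h),\qquad\partial_t^j\big(h^{-3}\im c-\gamma\big)=o(1),\label{c}\\
\|\partial_t^j\omega_*\|_W+h^{1/6}\|\partial_t^j\vartheta_*\|_W\lesssim h^{-4j/3}.\label{dt}
\end{gather}
In $\cF$ we have
\begin{equation}\label{flux}
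\im(\bar\phi_*\omega_*)=\cO(h^3),\qquad\im(\bar\phi_*\vartheta_*)=\cO(h^2),\qquad
\im(\bar\phi_*\vartheta_*)=\mathsf j+o(h^2),
\end{equation}
where $\mathsf j$ is supported in $z\lesssim h$, $\ \int|\mathsf j|\lesssim h^2$, and $\int\mathsf j=\pi h^2\lambda^{-2}+o(h^2)$.
\end{proposition}

\begin{proposition}[Orr--Sommerfeld solvers]\label{P-solve}
Let $c=c(t)$, and let $f=\cO(1)$ in $Y$ on a subinterval of $I$.
\begin{itemize}
\item[(a)] For $n\ge2$, the equation $Orr_n\omega=f$ has a unique solution, and $\omega=\cO(\delta^{-1})$ in $\|\cdot\|_W$.
\item[(b)] There is a unique pair $(\omega,s)$, with $s(t)\in\mathbb C$, such that $Orr_1\omega+s\omega_*=f$ and
$m(G\omega)=0$. It satisfies $\omega=\cO(\delta^{-1})$ in $\|\cdot\|_W$ and $s=\cO(h^{-1/6})$.
\item[(c)] For $n\ge1$ we have $Sf=\cO(\delta^{-1})$ in $\|\cdot\|_W$. If $\omega=\cO(1)$ in $\|\cdot\|_W$, then
$S(U'G\omega)=\cO(h^{-1/6})$ in the same norm.
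\end{itemize}
\end{proposition}

\subsection{Reduction to a scalar equation}

For now $n\ge1$ and $c\in\cQ$ are arbitrary. On $\cZ$ define
\[
K\phi=GP(U''\phi),\qquad K_0\phi(z)=-\int\min(z,z')\,\frac{U''\phi}U(z')\,dz' .
\]
By symmetry of $S$, Lemma \ref{L-app}(a) and \eqref{b},
$K\phi(z)=-\int g_zEU''\phi+O(h^{2/3}\|\phi\|_\cZ)$. Hence \eqref{Elim} gives $K-K_0=o(1)$ in operator norm.

The function $U''/U$ is bounded and decays exponentially, so $K_0$ is compact. Also $K_0U=U$ and
$m\circ K_0=m$. A fixed point of $K_0$ solves $\phi''=(U''/U)\phi$ with $\phi(0)=0$, so it is a multiple of $U$.
Therefore $1-K_0+U\otimes m$ is injective, and hence invertible. It follows that
$\cT=1-K+U\otimes m$ has a uniformly bounded inverse. Define
\[
\phi_*=\cT^{-1}U,\qquad\omega_*=P(U''\phi_*),\qquad D=1-m(\phi_*),\qquad\cL f=m(\cT^{-1}GPf).
\]
Then $\phi_*=U+o(1)$ in $\cZ$, and $D=o(1)$. The function $D$ is holomorphic in $c$, and
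\begin{equation}\label{DU}
\phi_*-G\omega_*=DU .
\end{equation}
So $Orr_n\omega_*=0$ when $D=0$. In general, with $\phi=G\omega$, the equation $Orr_n\omega=f$ means
$\omega=P(U''\phi+f)$, and it is equivalent to
\begin{equation}\label{rep}
\phi=\cT^{-1}GPf+m(\phi)\phi_*,\qquad D\,m(\phi)=\cL f .
\end{equation}

Write $\omega_*=\eta+\beta b$, where $\eta=S(U''\phi_*)$ and $\beta=-\int e^{-\alpha z}\eta$.
Lemma \ref{L-airy} first gives $\|e^z\eta\|\lesssim h^{-1/6}$. By \eqref{ell} and \eqref{DU} we then have
$|\phi_*|\lesssim\min(h^{-1/6}z,1+z)$. Inserting this bound into Lemma \ref{L-airy} gives $\|e^z\eta\|\lesssim1$. Hence
\begin{equation}\label{star}
\|\omega_*\|_W\lesssim1,\qquad|\phi_*'|\lesssim1,\qquad|\phi_*|\lesssim z,\qquad\|\omega_*/d\|_W\lesssim h^{-3/2},
\end{equation}
where the last bound uses the weight $e^z/d$, \eqref{weights} and \eqref{b}.
Now Lemma \ref{L-app}(b) applies, and $\eta=U''\phi_*E+\mathsf e$. With \eqref{Elim} this yields
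$\int(1+z)|\eta-U''|=o(1)$. Consequently
\begin{equation}\label{phistar}
\beta=\lambda+o(1),\qquad\phi_*=U+o(z)+O(h^3).
\end{equation}
From \eqref{rep}, Lemma \ref{L-P} and \eqref{star}, every solution of $Orr_n\omega=f$ satisfies
\begin{equation}\label{apriori}
\|\omega\|_W\lesssim\|Pf\|_W+h^{-1/3}\|f\|_Y+|m(G\omega)|,\qquad|\cL f|\lesssim h^{-1/6}\|f\|_Y .
\end{equation}

\subsection{Expansion of the dispersion relation}

\begin{lemma}\label{L-D}
We have
\begin{equation}\label{D1}
-\|U'\|^2D=\lambda c-nh+o(h).
\end{equation}
For $n=1$ there is a continuous function $\varpi(c)=-\|U'\|^2+o(1)$ such that
\begin{equation}\label{D2}
\im(\varpi D)=\lambda\im c-\frac{\pi\dot\lambda(\re c)^3}{\lambda^2}-\frac{\lambda^2}{\sqrt{2hR\re c}}+o(h^3).
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{DU} by $U''$ and integrate:
\[
-\|U'\|^2D=\int U''\phi_*-\int(GU'')\,\omega_* .
\]
We have $GU''=U-1+e^{-\alpha z}+\alpha^2G(U-1)=U-\alpha z+O(h^2(1+z^2))$, and $|GU''|\lesssim z$.
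The parts $\mathsf e$ and $\beta b$ of $\omega_*$ therefore contribute $O(h^3)$.
By \eqref{E}, $UE=1+cE+O(\delta^3d^{-3})$. Hence
\[
-\|U'\|^2D=-\int(c-\alpha z)U''\phi_*E+O(h^2)=-\int(c-\alpha z)U''+o(h).
\]
Since $\int U''=-\lambda$ and $\int zU''=-1$, this is \eqref{D1}.

Let $\psi=G\omega_*$. Integration by parts shows that $\int\bar\psi\omega_*$ is real. We compute its
imaginary part in two pieces.

\emph{The wall layer.} We have $\psi=G\eta+\beta Gb$, and $\int\overline{Gb}\,b$ is real. Also
$(G\eta)'(0)=\beta$ and $\|(G\eta)''\|\lesssim1$, so $G\eta=\beta z+O(z^{3/2})$. By \eqref{b} and \eqref{phistar},
\[
\im\int\bar\psi\,\beta b=|\beta|^2\im\frac1\mu+o(h^3)=\frac{\lambda^2}{\sqrt{2hR\re c}}+o(h^3).
\]

\emph{The remaining part.} Put $\bar\varpi=\int UU''\phi_*E=-\|U'\|^2+o(1)$. By \eqref{DU} and Lemma \ref{L-app}(b),
\[
\im\int\bar\psi\eta=\int U''|\phi_*|^2\big(E_1+(\im c)E_2\big)+\im(\varpi D)+o(h^3).
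\]
On $|z-z_c|\le h^2$, \eqref{phistar} gives $U''|\phi_*|^2=\dot\lambda(\re c)^3/\lambda+o(h^3)$. Outside this interval,
$\int z^3e^{-z}|E_1|=O(h^4)$. So by \eqref{E12} the term with $E_1$ equals $\pi\dot\lambda(\re c)^3/\lambda^2+o(h^3)$.
Next, $\int_{z\le h^{1/2}}z^3d^{-2}=o(1)$, and therefore $\int U''|\phi_*|^2E_2=\int U''+o(1)=-\lambda+o(1)$.
The two pieces add up to zero, which is \eqref{D2}.
\end{proof}

We shall use the following interpolation fact. If a function on a fixed rectangle is $o(1)$, and all its
derivatives are $O(h^{-C})$ with $C$ independent of their order, then each derivative is $o(1)$.

\begin{lemma}\label{L-smooth}
At fixed $\im c$, all derivatives of $D$ with respect to $t$ and $\hat c=h^{-1}\re c$ are $O(1)$.
\end{lemma}

\begin{proof}
Fix $(t_1,c_1)$. For nearby $(t,c)$ let $r=z_c(t,c)/z_c(t_1,c_1)$. This function has bounded derivatives in
$(t,\hat c)$. By a dilation of $z$, the number $D$ is unchanged if $(U,\alpha,\eps)$ is replaced by
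$(U(t,r\,\cdot),r\alpha,r^{-2}\eps)$. We differentiate the dilated problem at $(t_1,c_1)$.

The coefficient $U(t,rz)-\re c$ vanishes at the fixed point $z_c(t_1,c_1)$, so its derivatives are $O(d)$.
Every derivative of $\cA$ thus has the form $O(d)+O(\delta^3)\partial_z^2$, with a constant second coefficient.
It maps the space on the left of Lemma \ref{L-airy} boundedly into the space on the right. Hence all derivatives of $S$
satisfy the estimate of that lemma. The derivatives of $b$ then satisfy the upper bounds in \eqref{b}, and those of
$g_z(z')$ are $O(\min(z,z'))$. Since
$\|e^z(z+h)U''\phi/d\|\lesssim\|\phi\|_\cZ$, all derivatives of $K$ are bounded on $\cZ$. The same follows for
$\cT^{-1}$, and so for $D$.
\end{proof}

\subsection{Proof of Propositions \ref{P-mode} and \ref{P-solve}}

\emph{The eigenvalue.} Let $n=1$. By Lemma \ref{L-D}, $\re(\varpi D)$ is negative on the left side of $\cQ$ and
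positive on the right side. If $C_0$ is large, $\im(\varpi D)$ is negative on the bottom and positive on the top. So $D$
has winding number one along $\partial\cQ$, and it has exactly one zero $c(t)$ in $\cQ$. Formulas \eqref{D1} and \eqref{D2} give
$c=h/\lambda+o(h)$ and $h^{-3}\im c=\gamma+o(1)$.

By Lemma \ref{L-smooth} and interpolation, the expansion \eqref{D1} of $D/h$ may be differentiated in $(t,\hat c)$.
As $D$ is holomorphic in $c$, all derivatives of $D/h$ in $(t,c/h)$ are bounded, and
\begin{equation}\label{Dc}
\partial_cD=-\lambda\|U'\|^{-2}+o(1).
\end{equation}
The implicit function theorem gives $\partial_t^jc=O(h)$. Interpolating once more gives \eqref{c}.

\medskip
\emph{Time derivatives of the mode.} For $j\ge1$ we have $|\partial_t^j(U-c)|\lesssim\zeta+h\lesssim h^{-4/3}d$.
Let $X=\sum_{i<j}\|\partial_t^i\omega_*\|_W$. Differentiating $Orr_1\omega_*=0$ and $m(G\omega_*)=1$ gives
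$Orr_1\partial_t^j\omega_*=f$, with
\[
\|f/d\|_W\lesssim h^{-4/3}X,\qquad\|f\|_Y+|m(G\partial_t^j\omega_*)|\lesssim X .
\]
Lemma \ref{L-P} and \eqref{apriori} give \eqref{dt} for $\omega_*$, by induction. The same argument applies to
$\cA\vartheta_*=U'\phi_*$, because $\|U'G\omega/d\|_W\lesssim h^{-1/6}\|\omega\|_W$.

\medskip
\emph{The fluxes.} By Lemma \ref{L-app}(b) and \eqref{b}, we have in $e^{-z}L^1$
\[
\im(\bar\phi_*\omega_*)=U''|\phi_*|^2\im E+O(h^3),\qquad
\im(\bar\phi_*\vartheta_*)=U'|\phi_*|^2\im E+o(h^3).
\]
By \eqref{E12} the first expression is $O(h^3)$. In the second, the term with $E_2$ is $O(h^{8/3})$, and the term with $E_1$
is $O(h^3)$ outside $|z-z_c|\le h^2$. Let $\mathsf j$ be the restriction of $U'|\phi_*|^2E_1$ to this interval.
By \eqref{E12} and \eqref{phistar}, its integral is $\pi(\re c)^2+o(h^2)$.
Finally, \eqref{dt} shows that $(\delta\partial_t)^j$ of either flux is $O(h^{j-1/6})$ in $\cF$, which is $O(h^3)$ for
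$j\ge4$. The intermediate derivatives follow by interpolation on intervals of length $\delta$.
This proves Proposition \ref{P-mode}.

\medskip
\emph{The solvers.} For $n\ge2$, \eqref{D1} gives $|D|\approx h$ at $c=c(t)$. So \eqref{rep} is uniquely solvable, with
$|m(\phi)|\lesssim h^{-7/6}\|f\|_Y$, and \eqref{apriori} gives $\|\omega\|_W\lesssim\delta^{-1}\|f\|_Y$.

Let $n=1$. Since $\partial_cP=P^2$, differentiating $\cT\phi_*=U$ in $c$ gives $\cT\partial_c\phi_*=GP\omega_*$.
Hence $\cL\omega_*=-\partial_cD$, which is bounded away from zero by \eqref{Dc}. By \eqref{rep} we must take
$s=\cL f/\cL\omega_*=O(h^{-1/6}\|f\|_Y)$. As $\|P\omega_*\|_W\lesssim h^{-3/2}$ by \eqref{star}, the estimate \eqref{apriori} for the
source $f-s\omega_*$ gives $\|\omega\|_W\lesssim\delta^{-1}\|f\|_Y$. At each fixed time, part (c) follows from Lemma \ref{L-P}.

Applying $\delta\partial_t$ to these equations produces an extra source whose $Y$ norm is
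$O(\delta\|\omega\|_W+\delta h^{-4/3}|s|)=O(\|f\|_Y)$. In (b) it also changes the normalization by $O(\delta\|\omega\|_W)$,
which a multiple of $\omega_*$ corrects. In the last statement of (c), the extra source divided by $d$ is bounded by the solution
itself. Induction on the number of derivatives completes the proof. \qed

\section{Construction of the cross-flow}\label{sec-cross}

We now prove Proposition \ref{P1}.

\subsection{Oblique flows}

Let $\xi=(x+y)/\sqrt2$. We look for a velocity of the form
\[
u=\Big(\frac{q+r}2,\ \frac{q-r}2,\ \frac w{\sqrt2}\Big)(t,\xi,z),\qquad q=U+\partial_z\psi,\quad w=-\partial_\xi\psi,\quad r=U+\vartheta .
\]
Then \eqref{NSR} says that $(q,w)$ is a planar flow of Reynolds number $R$ and that $r$ is a passive scalar.
With $\omega=\Delta\psi$, and without the force, the equations are
\begin{equation}\label{obl}
\begin{aligned}
\partial_t\omega+R\big(U\omega_\xi-U''\psi_\xi+(\psi_z\omega)_\xi-(\psi_\xi\omega)_z\big)&=\Delta\omega,\\
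\partial_t\vartheta+R\big(U\vartheta_\xi-U'\psi_\xi+(\psi_z\vartheta)_\xi-(\psi_\xi\vartheta)_z\big)&=\Delta\vartheta .
\end{aligned}
\end{equation}

By \eqref{c}, $\im c$ vanishes at a time $t_*=t_0+o(1)$. On the interval $J=\{|t-t_*|\le h^2|\log h|\}$,
\[
hR\im c=\big(R_0\dot\gamma(t_0)+o(1)\big)h^{-4}(t-t_*),\qquad\dot\gamma(t_0)<0 .
\]
Let $\chi_J$ be a fixed cutoff function, rescaled so that it is supported in $J$ and equals one on the middle half of $J$. Put
\[
a(t)=\chi_J(t)\exp\Big(hR\int_{t_*}^t\im c\Big),\qquad\theta=h\xi-hR\int_{t_*}^t\re c,\qquad A=h^{109/20}.
\]
Then $a=\cO(1)$ and $\int a^2\approx h^2$. The function $\dot a-hR(\im c)a$ is $\cO(h^p)$ for every $p$, because the
exponential is $O(e^{-|\log h|^2/C})$ wherever $\chi_J\neq1$.

We set
\[
\omega=\sum_{n\in\ZZ}a^{|n|}\Omega_ne^{in\theta},\qquad\vartheta=\sum_{n\in\ZZ}a^{|n|}\Theta_ne^{in\theta},
\]
with $\Omega_{-n}=\bar\Omega_n$, $\Theta_{-n}=\bar\Theta_n$ and $a^0=1$. For $n\ne0$ let $\Phi_n=G\Omega_n$, with
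$\alpha=|n|h$. The mean of $\partial_z\psi$ is $q_0=\int_0^z\Omega_0$, which we also denote by $\Phi_0'$. For $\Xi=\Omega$ or
$\Xi=\Theta$, and $n\ge1$, define
\[
Q_n(\Xi)=\sum_{j+l=n}a^{|j|+|l|-n}\Big(\Phi_j'\Xi_l-\frac jn(\Phi_j\Xi_l)'\Big),\qquad
F(\Xi)=\sum_{j\ge1}2j\,a^{2j}\im(\bar\Phi_j\Xi_j).
\]
We split the first harmonic as
\[
\Omega_1=A(B\omega_*+\tilde\Omega),\qquad\Theta_1=A(B\vartheta_*+\tilde\Theta),\qquad m(G\tilde\Omega)=0,\qquad B(t_*)=1,
\]
where $B=B(t)$ is a scalar. Let $\mathsf D_n=(inhR)^{-1}(\partial_t+n^2h^2)$, and let $\cA_n$ be the Airy operator for
$\alpha=nh$ and $c=c(t)$. Up to the negligible terms containing $\dot a-hR(\im c)a$, the system \eqref{obl} becomes
\begin{align}
Orr_1\tilde\Omega+(ihR)^{-1}\dot B\,\omega_*&=-B\,\mathsf D_1\omega_*-\mathsf D_1\tilde\Omega-A^{-1}Q_1(\Omega),\label{e1}\\
Orr_n\Omega_n&=-\mathsf D_n\Omega_n-Q_n(\Omega)\qquad(n\ge2),\label{e2}\\
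\cA_1\tilde\Theta&=U'G\tilde\Omega-\mathsf D_1(B\vartheta_*+\tilde\Theta)-A^{-1}Q_1(\Theta),\label{e3}\\
\cA_n\Theta_n&=U'\Phi_n-\mathsf D_n\Theta_n-Q_n(\Theta)\qquad(n\ge2),\label{e4}\\
(\partial_t-\partial_z^2)q_0&=hR\,F(\Omega),\qquad(\partial_t-\partial_z^2)\Theta_0=hR\,F(\Theta)'.\label{e5}
\end{align}
The functions $\tilde\Theta$, $\Theta_n$ and $q_0$ vanish at $z=0$. The means $q_0$ and $\Theta_0$ vanish before $J$.

\subsection{The iteration}

Let $X$ be the collection of $B$, $\tilde\Omega$, $\tilde\Theta$ and $(\Omega_n,\Theta_n)_{n\ne\pm1}$, with finitely many
nonzero harmonics. We say that $X$ \emph{has size} $\rho$ if, on $J$ and in the norm $\|\cdot\|_W$,
\begin{gather*}
B=\cO(\rho),\qquad\tilde\Omega=\cO(h^{5/2}\rho),\qquad\tilde\Theta=\cO(h^2\rho),\\
\Omega_n=\cO(h^{27/4}\rho),\qquad\Theta_n=\cO(h^{25/4}\rho)\qquad(n\ne\pm1).
\end{gather*}
Insert $X$ in the right sides of \eqref{e1}--\eqref{e5}. Then solve for the left sides, using Proposition \ref{P-solve} and
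the heat semigroup. The result has the form $X^0+\mathcal M_1(X)+\mathcal M_2(X)$. Here $X^0$ has $B=1$ and all other components zero,
and $\mathcal M_1$, $\mathcal M_2$ are linear and quadratic over $\RR$.

\begin{lemma}\label{L-iter}
If $X$ has size $1$, then $\mathcal M_1(X)$ and $\mathcal M_2(X)$ have size $h^{1/8}$.
\end{lemma}

\begin{proof}
We have $\Omega_1=\cO(A)$ and $\Theta_1=\cO(Ah^{-1/6})$. The operator $\mathsf D_n$ gains a factor $h^7\delta^{-1}=h^{14/3}$, and
$\mathsf D_1\omega_*=\cO(h^{17/3})$ by \eqref{dt}. By \eqref{ell}, each term of $Q_n(\Xi)$ is bounded in $Y$ by
$Ch^{-4/3}\|\Omega_j\|_W\|\Xi_l\|_W$. In $Q_1$, at least one of $j,l$ is different from $\pm1$. We mark the components of the output by a plus sign.

The right side of \eqref{e1} is
\[
\cO\big(h^{17/3}+h^{14/3+5/2}+h^{-4/3+27/4}\big)=\cO(h^{65/12})
\]
in $Y$. By Proposition \ref{P-solve}(b), $\tilde\Omega^+=\cO(h^{37/12})$ and $(hR)^{-1}\dot B^+=\cO(h^{21/4})$.
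Since $hR|J|\approx h^{-5}|\log h|$, we get $B^+-1=\cO(h^{1/4}|\log h|)$.

Parts (a) and (c) of the same proposition give, for $n\ge2$,
\begin{align*}
\Omega_n^+&=\cO\big(\delta^{-1}(h^{14/3+27/4}+h^{-4/3}A^2)\big)=\cO(h^7),\\
\tilde\Theta^+&=\cO\big(h^{-1/6+5/2}+\delta^{-1}(h^{14/3-1/6}+h^{-4/3+25/4})\big)=\cO(h^{13/6}),\\
\Theta_n^+&=\cO\big(h^{-1/6+27/4}+\delta^{-1}(h^{14/3+25/4}+h^{-3/2}A^2)\big)=\cO(h^{13/2}).
\end{align*}

The main terms of $F(\Omega)$ and $F(\Theta)$ are $2a^2A^2|B|^2$ times the fluxes in \eqref{flux}. The other terms are
estimated by the product bound in $\cF$. Since $A^2=h^{109/10}$, we obtain in $\cF$
\begin{align*}
F(\Omega)&=\cO(A^2h^3+A^2h^{5/2}+h^{27/2})=\cO(A^2h^{5/2}),\\
F(\Theta)&=\cO(A^2h^2+A^2h^{7/3}+h^{13})=\cO(A^2h^2).
\end{align*}
For the Dirichlet heat semigroup and $t\le1$, the operators $\partial_ze^{t\Delta}$ and $e^{t\Delta}\partial_z$ map $\cF$ to
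$e^{-z}L^2$ with norm $O(t^{-3/4})$. The sources are compactly supported in time, so time derivatives fall on them. As
$hR|J|^{1/4}\lesssim h^{-13/2}|\log h|$,
\[
\Omega_0^+=\cO(h^{69/10}|\log h|),\qquad\Theta_0^+=\cO(h^{32/5}|\log h|).
\]
Every component has gained at least the factor $h^{3/20}|\log h|\le h^{1/8}$. We estimated each term separately, so the bounds hold for
$\mathcal M_1$ and for $\mathcal M_2$.
\end{proof}

Define $X^{k+1}=X^0+\mathcal M_1(X^k)+\mathcal M_2(X^k)$. By polarization, the symmetric bilinear map associated with
$\mathcal M_2$ also gains $h^{1/8}$. By induction, $X^k-X^0$ has size $h^{1/8}$ and $X^k-X^{k-1}$ has size $h^{k/8}$.
The constants depend on $k$, and only finitely many steps will be made.

For each $l$ there is $C_l$, \emph{independent of $k$}, such that the components of $X^k$ are $\cO(h^{-C_l})$ in $e^{-z}H^l$.
This is known for $l=0$. If it holds for $l$, the right sides of \eqref{e1}--\eqref{e5} are bounded by a fixed power of $h$ in
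$e^{-z}H^{l-1}$. Solving each equation for the second $z$-derivative then gives the claim for $l+1$. The same argument applies
to $\omega_*$ and $\vartheta_*$. By interpolation, $X^k-X^{k-1}=\cO(h^{k/16-C_{2l}-1})$ in $e^{-z}H^l$.

The error of $X^k$ in \eqref{e1}--\eqref{e5} is the difference of the right sides at $X^k$ and at $X^{k-1}$. For large $k$ it is therefore
smaller than any prescribed power of $h$, in any prescribed space $e^{-z}H^l$. An error $\mathsf r$ in a nonzero harmonic of the vorticity
equation is the curl of the force $-\int_z^\infty\mathsf r$ in the equation for $q$. The errors in the equations for $q_0$ and $\vartheta$ are
already forces. All these forces are smooth and supported in $J$. Thus, for a fixed large $k$, we have an exact solution of \eqref{NSR} with a
force as in Proposition \ref{P1}. It is periodic by the choice of $h$, and it equals $(U,0,0)$ before $J$.

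\subsection{The flow left by the wave}

After $J$ we have $a=0$, and the solution is the parallel flow
\[
\big(U+\tfrac12(q_0+\Theta_0),\ \tfrac12(q_0-\Theta_0),\ 0\big).
\]
The sources in \eqref{e5} are evaluated at $X^{k-1}$, for which $B=1+o(1)$ and $\tilde\Theta=o(h^2)$. The bounds in the proof of Lemma
\ref{L-iter}, with \eqref{flux}, give in $\cF$
\[
F(\Omega)=o(A^2h^2),\qquad F(\Theta)=2A^2a^2\,\mathsf j+o(A^2h^2).
\]
Let $\mathcal G(t,z,z')$ be the Dirichlet heat kernel, so that $\partial_{z'}\mathcal G(t,z,0)=V_t(z)$. Then
\[
\Theta_0(t,z)=-hR\int_J\int_0^\infty\partial_{z'}\mathcal G(t-t',z,z')\,F(\Theta)(t',z')\,dz'dt' .
\]
The main term of the source is concentrated within distance $o(1)$ of $(t',z')=(t_0,0)$. Put
\[
M=\pi\lambda(t_0)^{-2}h^3RA^2\int a^2\approx h^{79/10}.
\]
For $t-t_0$ in a compact subset of $(0,\infty)$, the kernel is entire in $z$ and has Gaussian decay. Hence
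$\Theta_0=-2M(V_{t-t_0}+o(1))$ and $q_0=o(M)$, on the strip $|\im z|\le1$ and with the weight $e^{|\re z|}$.
Since $RM\approx h^{-1/10}\approx R^{1/80}$, Proposition \ref{P1} is proved. \qed

\section{Rayleigh equation for the cross-flow}\label{sec-ray}

\begin{lemma}\label{L-jet}
For all small $k>0$, the problem $(V_*-c)(\phi''-k^2\phi)=V_*''\phi$, $\ \phi(0)=\phi(\infty)=0$, has a nonzero solution with $\im c>0$.
\end{lemma}

\begin{proof}
By scaling, take $V_*=ze^{-z^2/2}$. Its maximum $v=e^{-1/2}$ is attained only at $z=1$, and $V_*''(1)=-2v$. Let $c=v+k^{2/3}s$, where
$s$ lies in a small disc in the upper half plane centered at $s_0=(\pi/2)^{2/3}ve^{2\pi i/3}$. With $\phi=(V_*-c)X_1$, the equation becomes
\[
X_1'=k(V_*-c)^{-2}X_2,\qquad X_2'=k(V_*-c)^2X_1 .
\]
On $[0,2]$ we have $|V_*-c|\gtrsim k^{2/3}+(z-1)^2$, so $\int_0^2k|V_*-c|^{-2}\lesssim1$. The solution with data $(0,1)$ at $z=0$ therefore
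has $X_2=1+O(k)$. The substitution $z=1+k^{1/3}x$ gives, as $k\to0$,
\[
X_1(2)\to\int_\RR\frac{dx}{(s+vx^2)^2}=\frac\pi{2v^{1/2}s^{3/2}} .
\]
On $[2,\infty)$ the potential $V_*''/(V_*-c)$ is bounded and decays rapidly. The Volterra equation for the solution $\phi\sim-ce^{-kz}$ shows
that this solution is holomorphic in $c$, and that $e^{kz}\phi\to V_*-v$ uniformly as $k\to0$. The corresponding pair satisfies
$e^{kz}X_1^+\to1$ uniformly, and
\[
X_2^+(2)=-k\int_2^\infty(V_*-c)^2X_1^+\to-v^2 .
\]
So the determinant $X_1X_2^+-X_2X_1^+$ converges to $-1-\frac\pi2(v/s)^{3/2}$, uniformly on the disc. The limit has a simple zero at $s_0$,
and Hurwitz's theorem concludes the proof.
\end{proof}

Fix a wave number $\alpha\ne0$, and let $G$ now be the Dirichlet inverse of $\partial_z^2-\alpha^2$. The Euler equations linearized
at $V_*$ have the bounded generator $-i\alpha V_*+i\alpha V_*''G$ on vorticities in $H^{-1}$, that is, on velocities in $L^2$. The first term has
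purely imaginary spectrum, and the second is compact. Let $\Lambda(\alpha)\ge0$ be the largest real part in the spectrum. If it is positive, it is
attained by an eigenvalue. For each $\epsilon>0$ the group is $O(e^{(\Lambda(\alpha)+\epsilon)\tau})$ for $\tau\ge0$, and the energy estimate gives
$\Lambda(\alpha)\le\|V_*'\|_{L^\infty}$. By Lemma \ref{L-jet} we may fix $k>0$ with
\begin{equation}\label{Lam}
\Lambda:=\Lambda(k)>\tfrac34\sup_\alpha\Lambda(\alpha)>0 .
\end{equation}
Let $v_Ee^{ik(y-c_E\tau)}$ be an eigenmode with $k\im c_E=\Lambda$, and let $\phi_E$ be its stream function. By the Rayleigh equation, its vorticity
$\omega_E=V_*''\phi_E/(V_*-c_E)$ is holomorphic and decays rapidly in a half-strip around $\RR_+$.

\section{Nonlinear instability of the cross-flow}\label{sec-nl}

We now prove Proposition \ref{P2}. Write $(u_2,u_3)=(V,0)+v$, and work on the interval $-\tau_0\le\tau\le0$, where
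$\tau_0=N|\log\kappa|/\Lambda$. The constants that determine $\sigma_0$ will not depend on $N$ or $a$.

\subsection{Energy estimates}

\begin{lemma}\label{L-L2}
Fix $\alpha\ne0$ and $\epsilon>0$. For small $\kappa$, the propagator of the planar Navier--Stokes equations linearized at $V$, at
wave number $\alpha$, has $L^2$ norm at most $C_{\alpha,\epsilon}e^{(\Lambda(\alpha)+\epsilon)(\tau-\tau')}$.
\end{lemma}

\begin{proof}
Let $w$ be the vertical component of a solution $v$. The energy identity gives $\frac d{d\tau}\|v\|\le\|V'w\|$.
Take a sequence $\kappa\to0$ and solutions with data of norm one, and translate the initial time to $0$. On a fixed interval $[0,T_1]$ they are bounded
in $L^2$ and weakly equicontinuous in time. Along a subsequence they converge weakly, at every time, to a solution of the Euler equations linearized at
$V_*$, whose datum has norm at most one. By incompressibility $w$ is bounded in $H^1$, so $V'w$ converges strongly in $L^2$. Therefore
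\[
\limsup\|v(T_1)\|\le1+C\int_0^{T_1}e^{(\Lambda(\alpha)+\epsilon/2)\tau}d\tau<e^{(\Lambda(\alpha)+\epsilon)T_1},
\]
if $T_1$ was chosen large enough in terms of $\alpha$ and $\epsilon$. So for small $\kappa$ the last bound holds on every interval of length $T_1$, and we iterate it.
\end{proof}

It follows that, for all $n\ge2$ and all $\alpha\in k\ZZ$ with $0<|\alpha|\le nk$,
\begin{equation}\label{prop}
\text{the propagator is bounded in $L^2$ by }Ce^{\frac34n\Lambda(\tau-\tau')} .
\end{equation}
For large $n$ this is the energy estimate. The remaining cases are finite in number, and they follow from Lemma \ref{L-L2} and \eqref{Lam}.

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put
\[
v^E=\chi(\tau+\tau_0)\re\big(v_Ee^{ik(y-c_E\tau)}\big),\qquad f_1=\dot\chi(\tau+\tau_0)\re\big(v_Ee^{ik(y-c_E\tau)}\big).
\]
The force $f_1$ is $O(\kappa^N)$ in every Sobolev norm. Let $v_1$ solve the linearized Navier--Stokes equations with force $f_1$ and zero data.
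If $\phi_E$ is replaced by $\phi_E-\phi_E'(0)ze^{-z/\sqrt\kappa}$, the field $v^E$ changes by $O(\kappa^{1/4}e^{\Lambda\tau})$ in $L^2$.
The modified field satisfies the no-slip condition, and it solves the equation for $v_1$ with an $L^2$ error $O((\kappa^{1/4}+\kappa^a)e^{\Lambda\tau})$.
Lemma \ref{L-L2}, with $\epsilon$ small in terms of $N$ and $a$, gives
\begin{equation}\label{v1}
\|v_1-v^E\|_{L^2}=o(1)\,e^{\Lambda\tau}.
\end{equation}
For $n\ge2$, let $v_n$ solve the linearized equations with zero data and force $-\sum_{j+l=n}v_j\cdot\nabla v_l$. It is smooth, and it contains only wave numbers
$\alpha\in k\ZZ$ with $|\alpha|\le nk$.

\subsection{Analytic estimates}

Let $\theta_0$ be small, and let $0<\theta\le\theta_0$. Consider the contours $\Gamma_{\theta'}=\{x+i\theta'\zeta(x):x>0\}$, and functions that are holomorphic on
their union over $|\theta'|<\theta$. Define
\[
\|\omega\|_\theta=\sup_{|\theta'|<\theta}\int_{\Gamma_{\theta'}}|\omega|\,|dz|,\qquad
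\nn\omega_{n,\theta}=\sup_{-\tau_0\le\tau\le0}e^{-n\Lambda\tau}\|\omega(\tau)\|_\theta .
\]
For functions of $(y,z)$ we sum these norms over the wave numbers. Applying Cauchy's inequality, in its area form, on discs of radius comparable to
$(\theta'-\theta)\zeta(\re z)$ gives
\begin{equation}\label{Cauchy}
\|\zeta(\re z)\,\omega'\|_\theta\lesssim(\theta'-\theta)^{-1}\|\omega\|_{\theta'}\qquad(\theta<\theta').
\end{equation}
The integral defining $\phi=G\omega$ may be moved to the contour through $z$. This gives
\begin{equation}\label{ellc}
|\phi'|\lesssim\|\omega\|_\theta,\qquad|\alpha\phi|\lesssim\min(|\alpha z|,1)\,\|\omega\|_\theta .
\end{equation}
For $\alpha=0$ we put $\phi'=-\int_z^\infty\omega$. For $\alpha\ne0$, the velocity $\nabla^\perp G\omega$ has $L^2$ norm $O(|\alpha|^{-1/2}\|\omega\|_{L^1})$.

\begin{lemma}\label{L-an}
There are $\theta_0,\theta_1>0$ such that the following holds for $0<\theta\le\theta_0$, $\ 1\le n\le\theta_1/\kappa$, and $\alpha\in k\ZZ$ with $|\alpha|\le nk$.
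Let $v$ solve the linearized Navier--Stokes equations at wave number $\alpha$, with zero data and a smooth force whose curl is $\mathcal N$.
Then its vorticity satisfies
\[
\nn\omega_{n,\theta}\lesssim\frac1n\Big(\nn{\mathcal N}_{n,\theta}+|\alpha|^{1/2}\sup_\tau e^{-n\Lambda\tau}\|v\|\Big).
\]
For $n\ge2$ the last term may be omitted.
\end{lemma}

\begin{proof}
We may assume $\alpha\ge0$. The no-slip condition reads $\int e^{-\alpha z}\omega=0$. Differentiating it in time, we find
\begin{equation}\label{Robin}
\partial_\tau\omega+i\alpha V\omega-\kappa(\partial_z^2-\alpha^2)\omega=\mathcal N_1,\qquad\kappa(\partial_z+\alpha)\omega|_{z=0}=g,
\end{equation}
where
\[
\mathcal N_1=\mathcal N+i\alpha V''\phi,\qquad g=\int_0^\infty e^{-\alpha z}\big(\mathcal N+i\alpha(V''\phi-V\omega)\big)dz .
\]

\emph{Step 1: $\mathcal N_1$ and $g$ given.} Let
\[
H_s(z,z')=(4\pi\kappa s)^{-1/2}\big(e^{-(z-z')^2/4\kappa s}+e^{-(z+z')^2/4\kappa s}\big)
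\]
be the Neumann heat kernel. It obeys Gaussian bounds when $z$ and $z'$ lie on the same contour. So it is bounded for $\|\cdot\|_\theta$, while
$\partial_zH_s$ and the trace of $H_s$ at $z=0$ have norm $O((\kappa s)^{-1/2})$. With $s=\tau-\tau'$, put
\[
\omega^\sharp(\tau)=\int_{-\tau_0}^\tau\cE\,\big[H_s\mathcal N_1(\tau')-g(\tau')H_s(\cdot,0)\big]d\tau',\qquad
\cE=\exp\Big(-i\alpha\int_{\tau'}^\tau V(\cdot,z)\Big).
\]
Since $|\im V|\lesssim\theta_0$, we have $|\cE|\le e^{n\Lambda s/2}$ for small $\theta_0$. Also $|\cE'|\lesssim ns|\cE|$,
$\ |\cE''|\lesssim(ns+n^2s^2)|\cE|$, and $\cE=1$ at $z=0$. Let $\mathsf N=\nn{\mathcal N_1}_{n,\theta}+\sup e^{-n\Lambda\tau}|g|$. Then
$\nn{\omega^\sharp}_{n,\theta}\lesssim\mathsf N/n$.

The function $\omega^\sharp$ solves \eqref{Robin} up to errors. In the equation they come from $\kappa\cE''H_s$, $2\kappa\cE'\partial_zH_s$ and
$\kappa\alpha^2\omega^\sharp$. At the boundary they come from $\kappa\cE'H_s$ and $\kappa\alpha\omega^\sharp$. In the norms that define $\mathsf N$, their sum is at most
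\[
C\mathsf N\int_0^\infty\kappa\Big(n^2+ns+n^2s^2+\frac{n+ns}{\sqrt{\kappa s}}\Big)e^{-n\Lambda s/2}ds\lesssim\sqrt{\kappa n}\,\mathsf N .
\]
For small $\theta_1$, a Neumann series therefore solves \eqref{Robin} exactly, with $\nn\omega_{n,\theta}\lesssim\mathsf N/n$.

\emph{Step 2: the terms containing $\omega$.} These terms are bounded operators for $\|\cdot\|_\theta$. Iteration on short time intervals thus gives a solution of
the full problem with finite norm. By uniqueness, it is the vorticity of $v$. Comparing $\phi(z)$ with $\phi(\re z)$ and using \eqref{ellc}, we get
\[
\|\alpha V''\phi\|_\theta\lesssim\|v\|+\alpha\theta_0\|\omega\|_\theta .
\]
Next, $V''\phi-V\omega=(V'\phi-V\phi')'+\alpha^2V\phi$, and $|V|\lesssim z$. An integration by parts gives
\[
|g|\lesssim\|\mathcal N\|_{L^1}+\alpha\int e^{-\alpha z/2}(|\alpha\phi|+|\phi'|)\lesssim\|\mathcal N\|_\theta+\alpha^{1/2}\|v\| .
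\]
The terms containing $v$ are absent if $\alpha=0$, and otherwise $\alpha\ge k$. Since $\alpha\le nk$, the term containing $\theta_0$ is absorbed
when $\theta_0$ is small. This proves the first statement. For $n\ge2$ and $\alpha\ne0$, Duhamel's formula and \eqref{prop} give
$\alpha^{1/2}\|v\|\lesssim e^{n\Lambda\tau}\nn{\mathcal N}_{n,\theta}$, which proves the second.
\end{proof}

Let $\omega_n$ be the vorticity of $v_n$, and let $n_0=\lfloor\theta_1/\kappa\rfloor$. By Lemma \ref{L-an} and \eqref{v1},
$\nn{\omega_1}_{1,\theta_0}\le C_1$. We claim that for a large constant $C_2$,
\begin{equation}\label{ind}
\nn{\omega_n}_{n,\theta}\le\frac{C_1}{n^3}\Big(\frac{C_2}{\theta_0-\theta}\Big)^{n-1}\qquad(1\le n\le n_0,\ 0<\theta<\theta_0).
\end{equation}
By \eqref{ellc},
\[
\|v_j\cdot\nabla\omega_l\|_\theta\lesssim\|\omega_j\|_\theta\big(l\|\omega_l\|_\theta+j\|\zeta\omega_l'\|_\theta\big).
\]
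Assume \eqref{ind} below the index $n$, and use \eqref{Cauchy} with $\theta'=\theta+(\theta_0-\theta)/(l+1)$. The source of $\omega_n$ is then bounded by
\[
\frac{CC_1^2\,C_2^{n-2}}{(\theta_0-\theta)^{n-1}}\sum_{j+l=n}\frac{jl}{j^3l^3}\lesssim\frac{C_1^2\,C_2^{n-2}}{n^2(\theta_0-\theta)^{n-1}} .
\]
Lemma \ref{L-an} gains a factor $1/n$, and \eqref{ind} follows.

\subsection{End of the proof of Proposition \ref{P2}}

By \eqref{ind} with $\theta=\theta_0/2$, we have $\|v_n\|_{L^\infty}\le C_3^ne^{n\Lambda\tau}$. The same bound holds in $L^2$ for the part of $v_n$ that has zero mean in $y$.
Fix a small $\sigma>0$, and let
\[
v_{\rm app}=\sum_{n\le n_0}\sigma^nv_n .
\]
Then $\|v_{\rm app}\|_{L^\infty}\lesssim\sigma e^{\Lambda\tau}$ and $\|v_{\rm app}-\sigma v_1\|_{L^\infty}\lesssim\sigma^2$. The field $v_{\rm app}$ solves the nonlinear equations
with force $\sigma f_1$, up to the divergence of $\sum\sigma^{j+l}v_j\otimes v_l$, where $j,l\le n_0<j+l$. Products of two means have zero divergence and may be dropped. The
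remaining tensor is $O(2^{-n_0})$ in $L^2$.

Let $v$ be the exact solution with force $\sigma f_1$ and zero data, and let $\tilde v=v-v_{\rm app}$. The energy estimate gives
\[
\frac d{d\tau}\|\tilde v\|_{L^2}^2\le C\Big(1+\frac{\sigma^2e^{2\Lambda\tau}}\kappa\Big)\|\tilde v\|_{L^2}^2+\frac C\kappa\,4^{-n_0}.
\]
Hence $\|\tilde v\|_{L^2}^2\lesssim\kappa^{-1}\tau_0\,4^{-n_0}e^{C\tau_0+C\sigma^2/\kappa}$. This is $o(1)$ if $\sigma^2$ is small compared with $\theta_1$.
With \eqref{v1}, the vertical components therefore satisfy $w=\sigma w^E+O(\sigma^2)+o(1)$ in $L^2_{\rm loc}$, for $-1\le\tau\le0$.

Finally, let $\vartheta=u_1-\bar U$. It is bounded, by the maximum principle, and it solves
\[
\partial_\tau\vartheta+V\partial_y\vartheta+v\cdot\nabla\vartheta-\kappa\Delta\vartheta=-w\bar U' .
\]
The functions $w^E$ and $U_*'$ are analytic in $z$ and not identically zero. So there is a smooth test function $\varphi$, periodic in $y$ and compactly supported in
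$\{-1<\tau<0,\ 0<z<Z_0\}$ for some $Z_0$, with $\int w^EU_*'\varphi=1$. Testing the equation against $\varphi$ gives
\[
\sigma+O(\sigma^2)+o(1)=\int\vartheta\,(\partial_\tau+V\partial_y+v\cdot\nabla+\kappa\Delta)\varphi
\le C\sup_{-1\le\tau\le0}\|\vartheta\|_{L^1(z<Z_0)}+o(1).
\]
For a fixed small $\sigma$ this proves the proposition, with $\sigma_0=\sigma/(2C)$. \qed

\section{Proof of the main theorems}\label{sec-end}

\emph{Admissible times.} The difference $U-U_+\erf(z/2\sqrt t)$ is the heat flow of an odd integrable function. Hence
$U(t,\sqrt t\,z)\to U_+\erf(z/2)$ in $C^5(\RR_+)$ as $t\to\infty$. The numbers $\lambda$, $\dot\lambda$, $\ddot\lambda$ are the first, third and fifth
$z$-derivatives of $U$ at the wall. For the error function, $\lambda$ is a positive multiple of $t^{-1/2}$, and $2\lambda\ddot\lambda=6\dot\lambda^2$. So \eqref{H} holds
for all large times. It holds for all $t_0>0$ when $U_0\equiv1$ or $U_0=\erf z$. For $U_0=\tanh z$ we have $(\lambda,\dot\lambda,\ddot\lambda)=(1,-2,16)$ at $t=0$, so
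\eqref{H} holds for all small times.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $r\ge4/\eta_0$. Measure time in units of $r^2$, length in units of $r\sqrt\nu$, and velocity in units of $U_+$. This preserves \eqref{H}, and it turns \eqref{NS} into
\eqref{NSR} with
\[
\sqrt2R=rU_+\nu^{-1/2},\qquad\Pi=r^{-1}\nu^{-1/2}.
\]
We keep the names $t_0$ and $T$ for the rescaled times. Proposition \ref{P1} gives the parallel flow $(\bar U,MV,0)$ near the time $T$. Put
\[
\kappa=(\sqrt2RM)^{-1}\approx R^{-1/80},\qquad\tau=(t-T)/\kappa,
\]
and divide $(u_2,u_3)$ by $M$. For flows independent of $x$, \eqref{NSR} then becomes \eqref{25D}. Since $\kappa|\log\kappa|^2=o(1)$, the hypothesis of Proposition \ref{P2}
holds with $V_*=V_{T-t_0}$ and $U_*=U(T,\cdot)$.

To match the period, choose $k'\in\Pi^{-1}\ZZ$ with $|k'-k|\le\Pi^{-1}$. Multiply $y$, $z$, $\tau$ and $\kappa$ by $k'/k=1+o(1)$. This preserves both \eqref{25D} and the
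hypothesis. Proposition \ref{P2} now yields a global solution of \eqref{NSR}. At a time $T-O(\kappa)$, the average of $|u_1-U|$ over the slab $0<z<2Z_0$ is bounded
below by a positive constant that is independent of $N$. In the original variables the slab has thickness comparable to $\sqrt\nu$, and \eqref{dev} follows from H\"older's inequality.

The numbers $h$, $\kappa$, $M$, $R$ and $\Pi$ are comparable to fixed powers of $\nu$. So for each integer $N'$ we can choose $N$ in the two propositions in such a way that
$\sup_t\|f^\nu\|_{H^{N'}}\le\nu^{N'}$ for all $\nu\le\nu_{N'}$. As $\sigma$ does not depend on $N'$, we may let $N'$ tend slowly to infinity as $\nu\to0$. This gives \eqref{smallf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plate}]
Make the same change of scale with $r=\nu^{\theta/2}$. It leaves $U=\erf(z/2\sqrt t)$ unchanged, and it gives
\[
\sqrt2R=\nu^{-(1-\theta)/2},\qquad\Pi=\nu^{-(1+\theta)/2}\ge R .
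\]
Apply the preceding argument with $t_0=1/2$ and $T=1$. The lower bound depends only on these two times and on the error function, so it is an absolute constant. In the original
variables it is reached at a time $T_\nu\le r^2=\nu^\theta$.
\end{proof}

\end{document}
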